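\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\df}{{\,\stackrel{\mathrm{def}}{=}\,}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ASL}{ASL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title[Affine-invariant point processes]{Asymptotic classification and statistics of affine-invariant point processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

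\begin{abstract}
We study ergodic $\ASL_d(\R)$-invariant point processes of intensity one, with no assumption on how they are constructed. We show that in high dimension there is only one, up to an exponentially small error: on a set of volume $V$, every such process is within $Ce^{CV}(16/27)^{d/2}$ of the Poisson process in total variation, and the constant $16/27$ is optimal. In each dimension $d\geq 2$ we prove a Siegel--Rogers formula up to order $d$, we show that Siegel--Veech transforms lie in weak $L^{d+1}$, and we show that two points see each other with probability at least $1/\zeta(d)$. Random grids are extremal for all three bounds.
\end{abstract}

\maketitle

\section{Introduction}

A {\em point process} in $\R^d$ is a Borel probability measure $\mu$ on the space $\NN$ of locally finite subsets of $\R^d$. If $\mu$ is translation invariant, the expected number of points in a Borel set is a fixed multiple of its volume, and this multiple is the {\em intensity} of $\mu$. Let $d\geq 2$ and let $G=\ASL_d(\R)$ be the group of affine maps of determinant one. We will call $\mu$ an {\em affine process} if it is invariant and ergodic under $G$ and has intensity one. Any finite positive intensity can be brought to one by a dilation.

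The two classical examples are the Poisson process and the Haar--Siegel measure on grids (translates of lattices) of covolume one. Many more were found by Marklof and Str\"ombergsson \cite{MS} in their work on the Lorentz gas in a quasicrystal, and one can also take unions and random subsets. Marklof asked for a classification of all affine processes (see \cite[\S1.3]{FM}). R\"uhr, Smilansky and Weiss \cite{RSW} classified those supported on irreducible cut-and-project sets, the affine {\em RMS measures}, and used the resulting list of algebraic groups to study their statistics. Fr\k{a}czyk and Machado \cite{FM} solved the analogous problem for subsets of $\Z^d$, $d\geq 3$.

A general affine process does not come with a homogeneous space, so Ratner's theorems and reduction theory are not available. In this paper we answer Marklof's question up to an error exponentially small in $d$, with the optimal exponential rate. We also show that the basic statistical laws of RMS measures follow from invariance alone.

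\subsection{Classification in high dimension}
Let $\mu_{\mathrm{P}}$ be the Poisson process of intensity one. For a Borel set $S\subset\R^d$ of finite volume, put
$$
\dist_S(\mu)\df\sup_{0\leq\varphi\leq1}\left|\int\varphi(\Lambda\cap S)\,d\mu(\Lambda)-\int\varphi(\Lambda\cap S)\,d\mu_{\mathrm{P}}(\Lambda)\right|,
$$
where $\varphi$ ranges over Borel functions on finite subsets of $S$. This is the total variation distance between the two processes on $S$.

\begin{thm}\label{thm: main}
There is an absolute constant $C$ such that for every $d\geq2$, every affine process $\mu$ in $\R^d$ and every Borel set $S\subset\R^d$ of volume $V<\infty$,
\begin{equation}\label{eq: main}
\dist_S(\mu)\leq Ce^{CV}\left(\frac{16}{27}\right)^{d/2}.
\end{equation}
If $d$ is large, $\mu$ is the Haar--Siegel measure on grids and $S$ is a ball of volume one, then $\dist_S(\mu)\geq C^{-1}d^{-3}(16/27)^{d/2}$.
\end{thm}

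Thus there is $c>0$ such that on sets of volume at most $cd$, all affine processes agree up to an exponentially small error. For random lattices, Poisson behavior in high dimension goes back to Rogers \cite{Rogers56} and Schmidt \cite{Schmidt58}; see also S\"odergren \cite{Sodergren}. The closest earlier result is the recent total variation estimate of Klartag \cite{Klartag}. Lattices over number fields are treated in \cite{GSV}. These works concern particular homogeneous measures, for which explicit moment formulas are available.

To our knowledge Theorem \ref{thm: main} is new even for RMS measures, where it holds uniformly in the number field, the internal dimension and the window. For instance, the limiting free path length distribution of \cite{MS}, for random initial data, is the probability that an affine process avoids a cylinder. In high dimension it is therefore close to exponential for every quasicrystal considered there.

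The theorem also has a consequence in fixed dimension. Let $\Lambda$ be drawn from an affine process in $\R^k$, $k>d$, and let $W\subset\R^{k-d}$ be a Borel set of volume one. We call the law of the projection of $\Lambda\cap(\R^d\times W)$ to $\R^d$ a {\em section from dimension $k$}.

\begin{cor}\label{cor: section}
A section $\mu$ from dimension $k$ satisfies $\dist_S(\mu)\leq Ce^{C\vol(S)}(16/27)^{k/2}$. In particular, the Poisson process is the only point process in $\R^d$ which is a section from arbitrarily large dimensions.
\end{cor}

This follows by applying Theorem \ref{thm: main} to $S\times W$. It is an affine counterpart of the finite de Finetti theorem of Diaconis and Freedman \cite{DF}.

\subsection{A formula of Siegel and Rogers}
From now on, {\em independent} means affinely independent. Let $\II_k\subset(\R^d)^k$ be the set of independent $k$-tuples. The {\em Siegel--Veech transform} of a function $f$ on $\R^d$ is $\hat f(\Lambda)\df\sum_{p\in\Lambda}f(p)$.

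\begin{thm}\label{thm: rogers}
Let $\mu$ be an affine process and let $1\leq k\leq d$. For every nonnegative Borel function $f$ on $(\R^d)^k$,
\begin{equation}\label{eq: rogers}
\int\sum_{x\in\Lambda^k\cap\,\II_k}f(x)\,d\mu(\Lambda)=\int_{(\R^d)^k}f(x)\,dx.
\end{equation}
In particular, $\Var_\mu(\hat f)=\int f^2$ for every real $f\in L^1(\R^d)\cap L^2(\R^d)$.
\end{thm}

The case $k=1$ is the definition of the intensity; compare Veech \cite{Veech}. For grids, \eqref{eq: rogers} is the affine form of the main term in the formula of Rogers \cite{Rogers55}; see also \cite{Athreya}. For RMS measures see \cite[Thms.\ 1.3 and 1.4]{RSW}. We do not assume that any moment beyond the first is finite.

As in Schmidt's work \cite{Schmidt60}, the variance identity gives a counting theorem. Let $\{\Omega_T\}_{T\geq 0}$ be an increasing family of Borel sets with $\vol(\Omega_T)=T$. The variables $\#(\Lambda\cap\Omega_{n+1}\smallsetminus\Omega_n)-1$ are orthonormal, so the Rademacher--Menshov theorem and monotonicity give
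$$
\#(\Lambda\cap\Omega_T)=T+O\big(T^{\frac12+\varepsilon}\big)\quad\text{for $\mu$-a.e.\ }\Lambda .
$$
This extends the affine case of \cite[Thm.\ 1.5]{RSW} to all affine processes.

\subsection{Integrability}
Let $B$ be the closed unit ball in $\R^d$.

\begin{thm}\label{thm: tail}
For each $d\geq2$ there is $C_d$ such that every affine process in $\R^d$ satisfies
$$
\mu\{\Lambda:\#(\Lambda\cap B)\geq n\}\leq C_d\,n^{-(d+1)}\qquad(n\geq1).
$$
Consequently $\hat f\in L^p(\mu)$ for all $f\in C_c(\R^d)$ and $p<d+1$.
\end{thm}

The integrability exponent of each RMS measure was computed by reduction theory in \cite[Thm.\ 1.2]{RSW}. For affine measures associated with $\SL_d$ over a number field it equals $d+1$, as it does for grids. So Theorem \ref{thm: tail} is sharp, and no affine process has a smaller exponent than these arithmetic examples.

\subsection{Visibility}
Two points of $\Lambda$ {\em see each other} if the open segment between them contains no point of $\Lambda$. By Theorem \ref{thm: rogers} and invariance there is $v(\mu)\in[0,1]$ such that the expected number of such ordered pairs in a set $S$ is $v(\mu)\vol(S)^2$.

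\begin{thm}\label{thm: visible}
Every affine process satisfies $v(\mu)\geq1/\zeta(d)$. Equality holds if and only if for $\mu$-a.e.\ $\Lambda$ there is a lattice $\LL$ such that $\Lambda$ lies in a translate of $\LL$ and is a union of translates of $2\LL$.
\end{thm}

For visibility from a fixed point in cut-and-project sets see \cite{MS2}, and see \cite{Shamir} for a lower bound of a similar form for certain such sets.

\subsection{Method and limitations}
Theorem \ref{thm: rogers} is proved by using shears to spread a small set over a large region, where the density of $\Lambda$ is known. It shows that up to order $d$, an affine process differs from the Poisson process only through its dependent tuples. For lattices these can be listed. In general they cannot, and we use a geometric principle instead: many points on a flat force a simplex of small nonzero volume, and by Theorem \ref{thm: rogers} such simplices are rare.

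We do not obtain an exact classification in any fixed dimension, so Marklof's question in that form remains open. We also do not treat processes which are invariant only under $\SL_d(\R)$.

\section{Basics}\label{sec: basics}
We fix an affine process $\mu$, write $\E$ for integration against $\mu$, and write $N(A)\df\#(\Lambda\cap A)$. A {\em flat} is an affine subspace, and $\aff(x)$ is the flat spanned by $x$. For a tuple $x=(x_0,\ldots,x_j)$, let $\delta(x)$ be the $j$-dimensional volume of the parallelepiped with edges $x_i-x_0$.

\subsection{Density}
\begin{lem}\label{lem: density}
There is a sequence $R_i\to\infty$ such that for $\mu$-a.e.\ $\Lambda$,
\begin{equation}\label{eq: density}
R_i^{-d}\sum_{q\in\Lambda}f(q/R_i)\longrightarrow\int f\qquad\text{for all }f\in C_c(\R^d).
\end{equation}
\end{lem}

\begin{proof}
By the mean ergodic theorem for translations, there is a translation invariant function $D$ with $\E D=1$ such that $R^{-d}N(RQ)\to D\vol(Q)$ in $L^1(\mu)$ for every box $Q$. Approximating by step functions, $R^{-d}\sum_{q\in\Lambda}f(q/R)\to D\int f$ in $L^1(\mu)$ for every $f\in C_c(\R^d)$. Replacing $f$ by $f\circ g$ shows that $D$ is invariant under each $g\in\SL_d(\R)$, so $D=1$ by ergodicity. Now pass to a sequence along which the convergence holds almost everywhere for a countable convergence-determining family of functions $f$.
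\end{proof}

The set of $\Lambda$ satisfying \eqref{eq: density} is $G$-invariant.

\subsection{Palm measures}\label{subsec: palm}
Let $k\leq d$ and suppose \eqref{eq: rogers} holds for this $k$. By disintegration there are probability measures $\nu_x$ on $\NN$, for $x\in\II_k$, such that
\begin{equation}\label{eq: palm}
\E\sum_{x\in\Lambda^k\cap\,\II_k}\varphi(x,\Lambda)=\int_{\II_k}\int\varphi(x,\Lambda)\,d\nu_x(\Lambda)\,dx
\end{equation}
for all Borel $\varphi\geq0$. For each $g\in G$ we have $\nu_{gx}=g_*\nu_x$ for a.e.\ $x$. Since $\II_k$ is a single $G$-orbit, we may assume that this holds for all $g$ and $x$ (see \cite[Prop.\ B.5]{Zimmer}). In particular $\nu_x$ is invariant under every element of $G$ fixing $\aff(x)$ pointwise. Also, a $G$-invariant Borel set of full $\mu$-measure has full $\nu_x$-measure for a.e.\ $x$ by \eqref{eq: palm}, and hence for every $x$.

We will also use the {\em mass transport principle}: if the points of $\Lambda$ send nonnegative masses to each other by a measurable rule commuting with translations, then the expected mass sent from $[0,1)^d$ equals the expected mass received in it.

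\subsection{Three geometric results}
The first is the Blaschke--Petkantschin formula \cite[Thm.\ 7.2.1]{SW}. For $1\leq j\leq d$ there is $b_{d,j}>0$ such that every $\mathrm{O}(d)$-invariant Borel function $\varphi\geq0$ on $(\R^d)^j$ satisfies
\begin{equation}\label{eq: BP}
\int_{(\R^d)^j}\varphi(v)\,dv=b_{d,j}\int_{(\R^j)^j}\varphi(v)\,|\det v|^{d-j}\,dv.
\end{equation}

The second is the sharp form of Young's inequality \cite{Beckner,BL}. For $r\geq3$ and nonnegative functions $f_1,\ldots,f_r$ on $\R^d$,
\begin{equation}\label{eq: young}
\int_{\R^d}(f_1*\cdots*f_{r-1})\,f_r\leq\gamma_r^d\prod_{i=1}^r\|f_i\|_{\frac r{r-1}},\qquad\gamma_r^2\df\frac{r^{r-2}}{(r-1)^{r-1}}.
\end{equation}
Note that $2/r\leq\gamma_r^2\leq e/r$ and $\gamma_4^2=16/27$.

The third is a theorem of Beck \cite[Thm.\ 5.4]{Beck}.

\begin{thm}[Beck]\label{thm: beck}
For each $j\geq2$ there are $\alpha_j,\beta_j\in(0,\frac12]$ such that any set of $m$ points in $\R^j$ either has more than $\beta_jm$ points on one hyperplane, or spans at least $\alpha_jm^j$ distinct hyperplanes.
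\end{thm}

\section{The summation formula}\label{sec: formula}
We prove a stronger statement, which says that the points on a flat of codimension at least two do not affect the intensity away from it.

\begin{prop}\label{prop: off}
Let $k\leq d-1$ and suppose \eqref{eq: rogers} holds for $k$. Let $x\in\II_k$, let $F=\aff(x)$, and let $w\geq0$ be a Borel function of $\Lambda\cap F$. Then for every Borel set $A\subset\R^d\smallsetminus F$,
$$
\int w\,N(A)\,d\nu_x=\vol(A)\int w\,d\nu_x.
$$
\end{prop}

\begin{proof}
We may assume that $w$ is bounded. Since $\dim F\leq d-2$, for any given point outside $F$ there are unimodular affine coordinates $p=(p',p_d)\in\R^{d-1}\times\R$ in which $F\subset\{p_{d-1}=p_d=0\}$ and the given point has $p_d\neq0$. So it suffices to show, in such coordinates, that
\begin{equation}\label{eq: off}
\int w\hat f\,d\nu_x=\int f\cdot\int w\,d\nu_x
\end{equation}
for continuous $f\geq0$ with compact support in $\{p_d\neq0\}$.

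For $b\in\R^{d-1}$ and $t\in\R$ define
$$
u_b(p)=(p'+p_db,\ p_d),\qquad u'_t(p)=(p',\ p_d+tp_{d-1}).
$$
These maps fix $F$ pointwise, so they preserve both $\nu_x$ and $w$. Choose $(b,t)$ at random with a continuous density $\eta$ supported in $[1,2]^d$, and let $h=u'_tu_{Rb}$. We denote averaging over $h$ by $\langle\cdot\rangle_R$.

The point $q=h(p)/R$ has $q'=p_db+p'/R$ and $q_d=p_d/R+tq_{d-1}$. For $p$ in the support of $f$ and $R$ large, $q_{d-1}$ is bounded away from zero, and $q$ has density
$$
\psi_{R,p}(q)=\frac1{|p_d|^{d-1}|q_{d-1}|}\ \eta\left(\frac{q'-p'/R}{p_d},\ \frac{q_d-p_d/R}{q_{d-1}}\right).
$$
Hence the continuous functions $\Psi_R\df\int f(p)\psi_{R,p}\,dp$ have integral $\int f$, are supported in a fixed compact set, and converge uniformly as $R\to\infty$. Since $h$ preserves volume, $\langle f(h^{-1}q)\rangle_R=R^{-d}\Psi_R(q/R)$ for a.e.\ $q$, and by continuity for all $q$. By Lemma \ref{lem: density} and \S\ref{subsec: palm},
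\begin{equation}\label{eq: spread}
\langle\hat f(h^{-1}\Lambda)\rangle_{R_i}=R_i^{-d}\sum_{q\in\Lambda}\Psi_{R_i}(q/R_i)\longrightarrow\int f\qquad\text{for $\nu_x$-a.e.\ }\Lambda.
\end{equation}

By invariance, $\int w\hat f\,d\nu_x=\int w\,\langle\hat f(h^{-1}\Lambda)\rangle_{R_i}\,d\nu_x$, so Fatou's lemma gives the inequality $\geq$ in \eqref{eq: off}. For the other direction fix $M>0$. By invariance and concavity,
$$
\int w\min(\hat f,M)\,d\nu_x\leq\int w\min\big(\langle\hat f(h^{-1}\Lambda)\rangle_{R_i},M\big)\,d\nu_x .
$$
By \eqref{eq: spread} and bounded convergence, the right side tends to a limit which is at most $\int f\cdot\int w\,d\nu_x$. Now let $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: rogers}]
The case $k=1$ holds by assumption. A tuple $(x,y)$ belongs to $\II_{k+1}$ exactly when $x\in\II_k$ and $y\notin\aff(x)$. So for $k\leq d-1$, the step from $k$ to $k+1$ follows from \eqref{eq: palm} and Proposition \ref{prop: off} with $w=1$. Any two distinct points are independent, so the cases $k=1,2$ give $\E\hat f^2=\int f^2+(\int f)^2$.
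\end{proof}

In particular the measures $\nu_x$ are now defined for all $k\leq d$.

\section{Counting dependent tuples}\label{sec: dependent}

\subsection{The number of points on a flat}
Let $1\leq j\leq d-1$ and $x=(x_0,\ldots,x_j)\in\II_{j+1}$. We parametrize $\aff(x)$ by barycentric coordinates $\lambda\in\R^{j+1}$, $\sum\lambda_i=1$, and define a measure on the set of such $\lambda$ by
$$
\sigma_j(A)\df\int\#\Big\{\lambda\in A:\sum\lambda_ix_i\in\Lambda\Big\}\,d\nu_x(\Lambda).
$$
By equivariance it does not depend on $x$. It plays the role of the arithmetic coefficients in Rogers' formula. The following bound depends neither on $\mu$ nor on $d$, and is the main step toward Theorem \ref{thm: main}.

\begin{prop}\label{prop: flat}
If $d\geq4j+5$, then for all $T\geq1$,
$$
\sigma_j\{\lambda:\|\lambda\|_\infty\leq T\}\leq2\,(8j^2T)^{2j}.
$$
\end{prop}

\begin{proof}
Put $\rho=2jT$ and $Y=(4j\rho)^j=(8j^2T)^j$. Let $n_T(x,\Lambda)$ be the number of points of $\Lambda\cap\aff(x)$ with $\|\lambda\|_\infty\leq T$, and let
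$$
I\df\int n_T\,\one_{\{n_T>Y^2\}}\,d\nu_x ,
$$
which does not depend on $x$. The quantity to be bounded is at most $Y^2+I$, so it suffices to show that $I\leq1$.

\medskip
{\bf Step 1: A transport rule.}
For $p\in\Lambda$ and a $j$-flat $F$ through $p$, let $P(p,F)$ be the set of points of $\Lambda\cap F$ at distance at most $\rho$ from $p$, and let $n(p,F)=\#P(p,F)$. Say that $(p,F)$ is {\em crowded} if $P(p,F)$ spans $F$ and $n(p,F)>Y^2$.

A set of $n$ points spanning $\R^j$ has a triangulation with at least $n-j$ simplices: start with one simplex and insert the other points one at a time, each insertion increasing the number of simplices. Hence if $(p,F)$ is crowded and $n=n(p,F)$, there is an independent tuple $z=(z_0,\ldots,z_j)$ in $P(p,F)$ with
\begin{equation}\label{eq: small}
\delta(z)\leq\frac{j!\,(2\rho)^j}{n-j}\leq\frac Yn .
\end{equation}
For every crowded $(p,F)$ and every independent $(j+1)$-tuple $z$ in $P(p,F)$ with $\delta(z)\leq Y/n(p,F)$, let $p$ send mass $n(p,F)^{j+1}$ to $z_0$.

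\medskip
{\bf Step 2: The mass sent.}
Call $x\in\II_{j+1}$ {\em round} if the $d\times j$ matrix with columns $x_i-x_0$ has all its singular values in $[1,2]$. For round $x$, the points with $\|\lambda\|_\infty\leq T$, and in particular the $x_i$, lie within $\rho$ of $x_0$. So $n_T(x,\Lambda)\leq n(x_0,\aff(x))$, and $\Lambda$ contains at most $n(p,F)^j$ round tuples with $x_0=p$ and $\aff(x)=F$. By \eqref{eq: small}, the mass sent by $p$ is therefore at least the sum of $n_T\one_{\{n_T>Y^2\}}$ over the round tuples in $\Lambda$ with $x_0=p$.

The $j\times j$ matrices whose entries are within $1/(2j)$ of those of $\frac32\mathrm{Id}$ have singular values in $[1,2]$, and form a set of volume $j^{-j^2}$. By \eqref{eq: palm} and \eqref{eq: BP}, the expected mass sent from the unit cube is at least
\begin{equation}\label{eq: sent}
b_{d,j}\,j^{-j^2}I .
\end{equation}

\medskip
{\bf Step 3: The mass received.}
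Fix an independent tuple $z$ through which some mass is received, and let $\delta=\delta(z)$ and $F=\aff(z)$. Then $\delta<1/Y$ and $|z_i-z_0|\leq2\rho$. Every sender $p$ lies in $F$, within $\rho$ of $z_0$, and has $n(p,F)\leq Y/\delta$.

A ball of radius $\rho$ in $F$ can be covered by $5^j\leq Y$ balls of radius $\rho/2$. If one of these contains a sender $p$, then all senders in it belong to $P(p,F)$. So there are at most $Y^2/\delta$ senders, and the mass received through $z$ is at most $Y^{j+3}\delta^{-(j+2)}$. By \eqref{eq: rogers} and \eqref{eq: BP}, the expected mass received in the unit cube is at most
$$
b_{d,j}\,Y^{j+3}\int_{|v_i|\leq2\rho,\ |\det v|<1/Y}|\det v|^{d-2j-2}\,dv\leq b_{d,j}\,(4\rho)^{j^2}\,Y^{3j+5-d}.
$$
Comparing with \eqref{eq: sent}, and using $(4j\rho)^{j^2}=Y^j$, we get $I\leq Y^{4j+5-d}\leq1$.
\end{proof}

\subsection{Circuits}
A {\em circuit} is a dependent set whose proper subsets are all independent. It has at least three points. Let $c_r(S)$ be the expected number of circuits with $r$ points in $\Lambda\cap S$. Put $\kappa_3=\frac12$, and $\kappa_r=\gamma_r$ for $r\geq4$.

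\begin{prop}\label{prop: circuits}
If $3\leq r\leq d/4$ and $\vol(S)=V<\infty$, then
$$
c_r(S)\leq(4r)^{5r}\,\kappa_r^d\,\frac{V^{r-1}}{(r-1)!}.
$$
\end{prop}

\begin{proof}
Let $j=r-2$. The points of a circuit satisfy an affine relation with all coefficients nonzero. Solve it for a point $y$ whose coefficient has the smallest absolute value. This gives $y=\sum_{i=0}^j\lambda_ix_i$, where $x\in\II_{j+1}$ and $|\lambda_i|\geq1$ for all $i$. There are $(r-1)!$ ways to order $x$, so by \eqref{eq: palm},
$$
c_r(S)\leq\frac1{(r-1)!}\int_{\min|\lambda_i|\geq1}J(\lambda)\,d\sigma_j(\lambda),\quad\text{where }J(\lambda)\df\int_{S^{j+1}}\one_S\Big(\sum\lambda_ix_i\Big)dx.
$$
Integrating first in a variable with $|\lambda_i|$ maximal gives $J(\lambda)\leq V^{r-1}\|\lambda\|_\infty^{-d}$. Applying \eqref{eq: young} to the indicators of $\lambda_0S,\ldots,\lambda_jS$ and $S$ gives
$$
J(\lambda)\leq\gamma_r^d\,V^{r-1}\prod_i|\lambda_i|^{-d/r}\leq\gamma_r^d\,V^{r-1}.
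$$
When $r=3$, the conditions $\lambda_0+\lambda_1=1$ and $|\lambda_i|\geq1$ force $\|\lambda\|_\infty\geq2$. So in all cases, if $2^\ell\leq\|\lambda\|_\infty<2^{\ell+1}$ then
$$
J(\lambda)\leq V^{r-1}\min(\kappa_r,2^{-\ell})^d\leq V^{r-1}\kappa_r^{d-2j-1}2^{-\ell(2j+1)}.
$$
By Proposition \ref{prop: flat}, this range of $\lambda$ has $\sigma_j$-measure at most $2(4j)^{4j}2^{2j\ell}$. Summing over $\ell\geq0$, the integral of $J$ is at most $4(4j)^{4j}\kappa_r^{d-2j-1}V^{r-1}$. Finally $\kappa_r^{-2}\leq r+1$, so $4(4j)^{4j}\kappa_r^{-2j-1}\leq(4r)^{5r}$.
\end{proof}

The largest of the numbers $\kappa_r$ is $\kappa_4$. The constant in Theorem \ref{thm: main} thus comes from coplanar quadruples.

\section{Poisson approximation}\label{sec: poisson}

\subsection{Inclusion-exclusion over independent sets}
Truncated inclusion-exclusion is the usual route from moments to Poisson laws for random lattices, as in \cite{Schmidt58,Klartag}. It requires bounds for tuples satisfying several relations at once. We avoid these by summing only over independent subsets.

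\begin{lem}\label{lem: sieve}
If $1\leq L\leq d$ and $\vol(S)=V<\infty$, then
$$
\dist_S(\mu)\leq4\,\frac{(3V)^L}{L!}+2e^{3V}\sum_{r=3}^L3^rc_r(S).
$$
\end{lem}

\begin{proof}
Let $0\leq\varphi\leq1$, and for a finite set $A$ put
$$
\tilde\varphi(A)=\sum_{A'\subset A}(-1)^{\#(A\smallsetminus A')}\varphi(A').
$$
Then $|\tilde\varphi(A)|\leq2^{\#A}$ and $\varphi(X)=\sum_{A\subset X}\tilde\varphi(A)$ for every finite $X$. Let $\varphi_L(X)$ be the same sum restricted to independent sets $A$ with $\#A<L$. By Theorem \ref{thm: rogers}, $\varphi_L(\Lambda\cap S)$ has the same integral under $\mu$ and $\mu_{\mathrm{P}}$.

Say that a set has {\em defect one} if it is dependent, but becomes independent when a suitable point is removed. A {\em witness} is an independent set of $L$ points, or a set of defect one with at most $L$ points. We claim that
\begin{equation}\label{eq: witness}
|\varphi(X)-\varphi_L(X)|\leq2\sum_{\text{witnesses }U\subset X}3^{\#U}.
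\end{equation}
If $X$ is independent and $\#X<L$, the left side is zero. Otherwise, every independent $A\subset X$ with $\#A<L$ lies in a witness $U\subset X$. Indeed, extend $A$ to a maximal independent subset of $X$. If this has at least $L$ points, keep $L$ of them, including those of $A$. If it has fewer, it is not all of $X$, and we add one more point. Since $\sum_{A\subset U}2^{\#A}=3^{\#U}$, we get $|\varphi_L(X)|\leq\sum_U3^{\#U}$. This sum is at least $1\geq\varphi(X)$, which proves \eqref{eq: witness}.

Now take $X=\Lambda\cap S$. Under either measure, the independent witnesses contribute $(3V)^L/L!$ to the expectation of the sum in \eqref{eq: witness}. Under $\mu_{\mathrm{P}}$ there are almost surely no others.

A set of defect one contains exactly one circuit. Suppose the circuit has $r$ points and there are $\ell$ other points, with $r+\ell\leq L$. Listing the circuit first, we write the set as $(x_1,\ldots,x_{r-1},y,x_r,\ldots,x_{r+\ell-1})$, where $x$ is independent. The number of choices for $y$ depends only on $x_1,\ldots,x_{r-1}$ and on the points of $\Lambda$ in their span. So Proposition \ref{prop: off} allows us to sum out $x_{r+\ell-1},\ldots,x_r$ in turn, each giving a factor $V$. The expected number of these sets is therefore $c_r(S)V^\ell/\ell!$. Multiplying by $3^{r+\ell}$ and summing over $\ell$ and $r$ completes the proof.
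\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}, upper bound]
Since $\dist_S(\mu)\leq1$, we may assume $d\geq250$. Apply Lemma \ref{lem: sieve} with $L=\lfloor d/250\rfloor$. By Proposition \ref{prop: circuits} and $3\cdot4^5\leq5^5$,
$$
3^rc_r(S)\leq e^V(5r)^{5r}\kappa_r^d\qquad(3\leq r\leq L).
$$
For $r\geq5$ we have $\kappa_r^2\leq r^{-1/10}\kappa_4^2$. For $r=5$ this follows from $\kappa_5^2=125/256$, and for $r\geq6$ from $\kappa_r^2\leq e/r$. Hence for $5\leq r\leq L$,
$$
(5r)^{5r}\kappa_r^d\leq r^{10r-d/20}\kappa_4^d\leq r^{-r}\kappa_4^d .
$$
As $\kappa_3<\kappa_4$, the second term in Lemma \ref{lem: sieve} is at most an absolute constant times $e^{4V}\kappa_4^d$. For the first term put $a=3\kappa_4^{-250}$. Then
$$
\frac{(3V)^L}{L!}\leq(3/a)^Le^{aV}\leq\kappa_4^{d-250}e^{aV}.
$$
Since $\kappa_4^2=16/27$, this proves \eqref{eq: main}.
\end{proof}

\subsection{Optimality}
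\begin{proof}[Proof of Theorem \ref{thm: main}, lower bound]
Let $\mu$ be the Haar--Siegel measure on grids, let $S$ be the ball of volume one about the origin, and let $R$ be its radius. In this proof implicit constants are absolute and $d$ is large. Let $\Omega$ be the set of triples $x=(-y_0,y_1,y_2)$ such that
$$
1-\frac1{10d}\leq\frac{|y_i|}R\leq1,\qquad-\frac13-\frac2d\leq\frac{y_i\cdot y_k}{|y_i||y_k|}\leq-\frac13-\frac1d\quad(i\neq k).
$$
For three points chosen uniformly at random from $S$, the conditions on the lengths hold with probability $\gg1$. By \eqref{eq: BP}, the three cosines are distributed independently of the lengths, with density proportional to $(\det\Gamma)^{(d-4)/2}$, where $\Gamma$ is the Gram matrix of the directions. The constant of proportionality is at least $1/8$, because $\det\Gamma\leq1$. On $\Omega$ we have $\det\Gamma=16/27+O(1/d)$. Therefore $\vol(\Omega)\gg d^{-3}(16/27)^{d/2}$.

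For $x\in\Omega$,
$$
|x_1+x_2-x_0|^2\leq\Big(3-6\big(1-\tfrac1{10d}\big)^2\big(\tfrac13+\tfrac1d\big)\Big)R^2\leq R^2 .
$$
So a grid containing $x$ has four coplanar points in $S$. Under $\mu_{\mathrm{P}}$ this event has probability zero.

The edges $x_1-x_0$ and $x_2-x_0$ have squared lengths $(\frac43+O(\frac1d))R^2$ and inner product $O(R^2/d)$. Hence all points of $S\cap\aff(x)$ have $\|\lambda\|_\infty\leq5$, and Propositions \ref{prop: off} and \ref{prop: flat} give $\int N(S)\,d\nu_x\ll1$. There are at most $N(S)^3$ triples in $\Lambda^3\cap\Omega$. By \eqref{eq: palm} and Jensen's inequality,
$$
\dist_S(\mu)\geq\mu\{\Lambda^3\cap\Omega\neq\varnothing\}\geq\int_\Omega\int N(S)^{-3}\,d\nu_x\,dx\gg\vol(\Omega).\qedhere
$$
\end{proof}

\section{The integrability exponent}\label{sec: tail}
In this section implicit constants depend only on $d$. By Beck's theorem, a large cluster of points is well spread inside some flat. If the flat is proper, we will find many thin simplices and apply Theorem \ref{thm: rogers}. If it is all of $\R^d$, we need a bound on $(d+1)$-tuples, which that theorem does not supply. We begin with this bound. The use of a second moment estimate to gain the last power of $n$ was suggested by the incidence argument of Guth, Solomon and Wang \cite{GSW}.

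\subsection{Points near a spanned hyperplane}
Let $\HH=\HH(\Lambda)$ be the set of hyperplanes spanned by points of $\Lambda\cap B$. By Theorem \ref{thm: rogers}, $\E\,\#\HH\leq\vol(B)^d$.

\begin{prop}\label{prop: hyperplanes}
We have $\ \E\sum_{H\in\HH}N(B\smallsetminus H)\ll1$.
\end{prop}

\begin{proof}
For a hyperplane $H$, choose measurably a unit normal $\theta_H$, and let $s_H$ be the signed distance to $H$. Divide $B\smallsetminus H$ into the layers
$$
B_{H,\ell}=\{y\in B:2^{-\ell}<|s_H(y)|\leq2^{1-\ell}\},\qquad\ell\geq0.
$$
By monotone convergence it suffices to bound, independently of $M$,
$$
\Sigma\df\E\sum_{H\in\HH}\ \sum_{\ell=0}^{M-1}\min\big(N(B_{H,\ell}),M\big).
$$
Let $T\geq1$ be a parameter, which will tend to infinity. For a unit vector $\theta$ define the cylinders
$$
Z_a(\theta)=\{y:|y\cdot\theta|\leq a,\ |y-(y\cdot\theta)\theta|\leq aT\}.
$$

\medskip
{\bf Step 1: Shearing.}
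A sum over $H\in\HH$ can be written as a sum over the independent $d$-tuples $x$ in $\Lambda\cap B$, with $H=\aff(x)$, where $x$ is weighted by the reciprocal of the number of such tuples in $H$. This weight depends only on $\Lambda\cap H$. For $b\perp\theta_H$, the shear $u_b(y)=y+s_H(y)b$ fixes $H$ pointwise, so it preserves the weight and $\nu_x$. By \eqref{eq: palm}, $\Sigma$ is unchanged if we replace $B_{H,\ell}$ by $u_bB_{H,\ell}$ and average over $b$ in the ball of radius $2^\ell T$ in $\theta_H^\perp$.

If $q\in u_bB_{H,\ell}$, then $q\in Z_3(\theta_H)$, the index $\ell$ is determined by $s_H(q)$, and $b$ is confined to a ball of radius $2^\ell$ depending on $q$. The proportion of such $b$ is at most $T^{1-d}$. Hence
\begin{equation}\label{eq: sheared}
\Sigma\leq\E\sum_{H\in\HH}\min\big(M^2,\ T^{1-d}N(Z_3(\theta_H))\big).
\end{equation}

\medskip
{\bf Step 2: Grouping directions.}
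Partition the unit sphere into $O(T^{d-1})$ Borel cells $\omega$ of diameter at most $1/T$, and choose $\theta_\omega\in\omega$. If $\theta\in\omega$ then $Z_3(\theta)\subset Z_8(\theta_\omega)$. Let $m_\omega$ be the number of $H\in\HH$ with $\theta_H\in\omega$.

For each $\Lambda$ the set $\HH$ is finite. So once $T$ is large enough, hyperplanes of $\HH$ with normals in the same cell are parallel, hence disjoint, and then $m_\omega\leq N(B)$ for all $\omega$. The sum in \eqref{eq: sheared} is at most the integrable function $M^2\#\HH$. By dominated convergence, as $T\to\infty$,
\begin{equation}\label{eq: grouped}
\Sigma\leq T^{1-d}\sum_\omega\E\big[\min(m_\omega,N(B))\,N(Z_8(\theta_\omega))\big]+o(1).
\end{equation}

\medskip
{\bf Step 3: The variance.}
Fix $\omega$. Write $Z=Z_8(\theta_\omega)$, $Z'=Z_9(\theta_\omega)$ and $V=\vol(Z')\ll T^{d-1}$. The event $N(Z)\leq2V$ contributes at most $2V\,\E m_\omega$ to the expectation in \eqref{eq: grouped}. Its complement contributes at most
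$$
\E\big[N(B)\,N(Z)\,\one_{\{N(Z)>2V\}}\big].
$$
Translate $B$ and $Z$ by a vector $t\perp\theta_\omega$ with $|t|\leq T$. This does not change the expectation. We have $Z+t\subset Z'$, and the average of $N(B+t)$ over these $t$ is at most $T^{1-d}N(Z')$. So the last expectation is at most
$$
T^{1-d}\,\E\big[N(Z')^2\,\one_{\{N(Z')>2V\}}\big]\leq4T^{1-d}\Var_\mu N(Z')=4T^{1-d}V\ll1,
$$
by Theorem \ref{thm: rogers}. Summing over $\omega$ in \eqref{eq: grouped} and letting $T\to\infty$, we obtain $\Sigma\ll\E\,\#\HH+1\ll1$.
\end{proof}

\subsection{Large clusters}
\begin{proof}[Proof of Theorem \ref{thm: tail}]
We may assume that $n$ is large in terms of $d$. Suppose $X=\Lambda\cap B$ has at least $n$ points. Start with $F=\R^d$. As long as $j=\dim F\geq2$ and some hyperplane of $F$ contains more than a proportion $\beta_j$ of $X\cap F$, replace $F$ by that hyperplane. We end with a flat $F$ of dimension $j\geq1$ containing $m\gg n$ points of $X$. If $j\geq2$, no hyperplane of $F$ contains more than $m/2$ of them, and by Theorem \ref{thm: beck} they span $\gg m^j$ hyperplanes of $F$. We bound the probability separately for each value of $j$.

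\medskip
{\em Case 1: $j=d$.} Here $\sum_{H\in\HH}N(B\smallsetminus H)\gg n^{d+1}$. By Proposition \ref{prop: hyperplanes} and Markov's inequality, this has probability $\ll n^{-(d+1)}$.

\medskip
{\em Case 2: $j\leq d-1$.} We claim that
\begin{equation}\label{eq: thin}
X\text{ contains $\gg n^j$ tuples }x\in\II_{j+1}\text{ with }\delta(x)\ll1/n.
\end{equation}
If $j=1$, at least $m/2-1$ of the gaps between consecutive points of $X\cap F$ have length at most $4/m$, which proves the claim.

Let $j\geq2$. For an independent set $A\subset X\cap F$ of $j-1$ points, let $t(A)$ be the number of distinct hyperplanes of $F$ of the form $\aff(A\cup\{y\})$ with $y\in X\cap F$. We have $t(A)\leq m$ and $\sum_At(A)\gg m^j$, and there are at most $m^{j-1}$ sets $A$. So $t(A)\gg m$ for $\gg m^{j-1}$ of them.

For such an $A$, project $F$ orthogonally along $\aff(A)$ onto a plane. The $t=t(A)$ hyperplanes become distinct lines through a point. At least $t/2$ of the angles between consecutive lines are at most $2\pi/t$. For each of these angles choose points $y,y'\in X$ which together with $A$ span the two hyperplanes. Then $x=(A,y,y')$ is independent and $\delta(x)\leq2^j\cdot2\pi/t\ll1/m$. This proves \eqref{eq: thin}.

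In a bounded set of $j\times j$ matrices, those with $|\det v|\leq\varepsilon$ have volume $O(\varepsilon)$. Indeed, the last column is confined to a slab of width $2\varepsilon/\Delta$, where $\Delta$ is the volume spanned by the other columns, and $1/\Delta$ is locally integrable by \eqref{eq: BP} in $\R^j$. Since $j+1\leq d$, formulas \eqref{eq: rogers} and \eqref{eq: BP} show that the expected number of $x\in X^{j+1}\cap\II_{j+1}$ with $\delta(x)\leq\varepsilon$ is $O(\varepsilon^{d-j+1})$. By Markov's inequality, \eqref{eq: thin} has probability
$$
\ll n^{-j}\cdot n^{-(d-j+1)}=n^{-(d+1)}.
$$

This proves the tail bound. The assertion about $\hat f$ follows by covering the support of $f$ with finitely many unit balls.
\end{proof}

\section{Visible pairs}\label{sec: visible}
\begin{proof}[Proof of Theorem \ref{thm: visible}]
Say that an ordered pair $(x,y)$ of distinct points of $\Lambda$ has {\em type $j$} if the segment $[x,y]$ meets $\Lambda$ in exactly $j+1$ points. List them in order as $x=z_0,z_1,\ldots,z_j=y$, and put $t_i=|z_i-z_{i-1}|/|y-x|$, so that $\sum t_i=1$. Let $\tau_j$ be the distribution of $(t_1,\ldots,t_j)$ under $\nu_{(x,y)}$, restricted to the event that the type is $j$. It does not depend on $(x,y)$. Its total mass $p_j$ satisfies $\sum_jp_j=1$ and $p_1=v(\mu)$.

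Fix $i\leq j$. For given $t_1,\ldots,t_j$, the map $(x,y)\mapsto(z_{i-1},z_i)$ is linear with determinant $t_i^d$. So \eqref{eq: palm} gives, for Borel $f\geq0$,
$$
\E\sum_{(x,y)\text{ of type }j}f(z_{i-1},z_i)=\int t_i^{-d}\,d\tau_j\cdot\int f .
$$
The pair $(z_{i-1},z_i)$ has type $1$, and given $i$, $j$ and $\Lambda$ it determines $(x,y)$. Hence
\begin{equation}\label{eq: gap}
\int t_i^{-d}\,d\tau_j\leq p_1 .
\end{equation}
By convexity $\frac1j\sum_it_i^{-d}\geq j^d$, so averaging \eqref{eq: gap} over $i$ gives $p_j\leq j^{-d}p_1$. Summing over $j$, we get $1\leq\zeta(d)\,v(\mu)$.

Equality holds exactly when, for all $i\leq j$, we have $t_i=1/j$ almost surely and \eqref{eq: gap} is an equality. The latter means that almost surely every pair of type $1$ is the $i$-th gap of a pair of type $j$. So equality holds if and only if, almost surely,
\begin{equation}\label{eq: progression}
\begin{gathered}
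\text{every line through two points of $\Lambda$}\\
\text{meets $\Lambda$ in a two-sided infinite arithmetic progression.}
\end{gathered}
\end{equation}

Suppose \eqref{eq: progression} holds. Then $\Lambda$ is invariant under reflection in each of its points, and hence under translation by $2(x-y)$ for all $x,y\in\Lambda$. Let $\LL$ be the group generated by $\Lambda-\Lambda$. Then $\Lambda+2\LL=\Lambda$, so $\LL$ is discrete. It spans $\R^d$ by Lemma \ref{lem: density}, so it is a lattice, and $\Lambda$ has the stated form.

Conversely, suppose $\Lambda\subset x+\LL$ and $\Lambda+2\LL=\Lambda$. A line through two points of $\Lambda$ meets $x+\LL$ in a two-sided arithmetic progression, and $\Lambda$ contains either all of its terms or every second term. So \eqref{eq: progression} holds.
\end{proof}

\begin{thebibliography}{GSW19}

\bibitem[Ath14]{Athreya} J. S. Athreya, {\em Random affine lattices}, arXiv:1409.6355.

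\bibitem[Bec83]{Beck} J. Beck, {\em On the lattice property of the plane and some problems of Dirac, Motzkin and Erd\H{o}s in combinatorial geometry}, Combinatorica {\bf 3} (1983), 281--297.

\bibitem[Bec75]{Beckner} W. Beckner, {\em Inequalities in Fourier analysis}, Ann. of Math. {\bf 102} (1975), 159--182.

\bibitem[BL76]{BL} H. J. Brascamp and E. H. Lieb, {\em Best constants in Young's inequality, its converse, and its generalization to more than three functions}, Adv. Math. {\bf 20} (1976), 151--173.

\bibitem[DF80]{DF} P. Diaconis and D. Freedman, {\em Finite exchangeable sequences}, Ann. Probab. {\bf 8} (1980), 745--764.

\bibitem[FM26]{FM} M. Fr\k{a}czyk and S. Machado, {\em $\ASL_n(\Z)$ invariant random subsets of $\Z^n$}, arXiv:2605.16921.

\bibitem[GSV23]{GSV} N. Gargava, V. Serban and M. Viazovska, {\em Moments of the number of points in a bounded set for number field lattices}, arXiv:2308.15275.

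\bibitem[GSW19]{GSW} L. Guth, N. Solomon and H. Wang, {\em Incidence estimates for well spaced tubes}, Geom. Funct. Anal. {\bf 29} (2019), 1844--1863.

\bibitem[Kla26]{Klartag} B. Klartag, {\em Poisson approximation of random lattices}, arXiv:2605.10479.

\bibitem[MS14]{MS} J. Marklof and A. Str\"ombergsson, {\em Free path lengths in quasicrystals}, Comm. Math. Phys. {\bf 330} (2014), 723--755.

\bibitem[MS15]{MS2} J. Marklof and A. Str\"ombergsson, {\em Visibility and directions in quasicrystals}, Int. Math. Res. Not. (2015), 6588--6617.

\bibitem[Rog55]{Rogers55} C. A. Rogers, {\em Mean values over the space of lattices}, Acta Math. {\bf 94} (1955), 249--287.

\bibitem[Rog56]{Rogers56} C. A. Rogers, {\em The number of lattice points in a set}, Proc. London Math. Soc. (3) {\bf 6} (1956), 305--320.

\bibitem[RSW24]{RSW} R. R\"uhr, Y. Smilansky and B. Weiss, {\em Classification and statistics of cut-and-project sets}, J. Eur. Math. Soc. {\bf 26} (2024).

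\bibitem[Sch58]{Schmidt58} W. M. Schmidt, {\em The measure of the set of admissible lattices}, Proc. Amer. Math. Soc. {\bf 9} (1958), 390--403.

\bibitem[Sch60]{Schmidt60} W. M. Schmidt, {\em A metrical theorem in geometry of numbers}, Trans. Amer. Math. Soc. {\bf 95} (1960), 516--529.

\bibitem[SW08]{SW} R. Schneider and W. Weil, {\em Stochastic and integral geometry}, Springer, 2008.

\bibitem[Sha26]{Shamir} H. D. Shamir, {\em Density and holes of the visible points in certain cut-and-project sets}, arXiv:2611.08257.

\bibitem[S\"od11]{Sodergren} A. S\"odergren, {\em On the Poisson distribution of lengths of lattice vectors in a random lattice}, Math. Z. {\bf 269} (2011), 945--954.

\bibitem[Vee98]{Veech} W. A. Veech, {\em Siegel measures}, Ann. of Math. {\bf 148} (1998), 895--944.

\bibitem[Zim84]{Zimmer} R. J. Zimmer, {\em Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

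\end{document}
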